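\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\frz}{\mathfrak z}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bk}{\mathbf k}
\DeclareMathOperator{\Cp}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\intr}{int}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
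\newtheorem{remark}[theorem]{Remark}

\title{Almost Periodic Jacobi Matrices and Schr\"odinger Operators
with Prescribed Absolutely Continuous Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which sets occur as the absolutely continuous spectrum of an almost
periodic Jacobi matrix, or of an almost periodic Schr\"odinger operator on the line.
These are all essentially closed sets that are bounded, respectively bounded from
below. The frequencies can be prescribed as well, and the rest of the spectrum can be
given Hausdorff dimension zero. No Widom condition or other regularity of the set is needed.
\end{abstract}

The functional model on which Eichinger, Puchhammer and Yuditskii base the Jacobi flow
\cite{EPY} attaches to each finite union of intervals a torus of almost periodic Jacobi
matrices having this set as absolutely continuous (a.c.) spectrum. It is a basic
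question of inverse spectral theory which other sets can be prescribed in this way. We
show that there is no restriction apart from the obvious one.

Put $\varkappa(r)=(\log 1/r)^{-5}$. We call a subset of $\R$ \emph{$\varkappa$-null} if its
Hausdorff measure with gauge $\varkappa$ vanishes. Such a set has Hausdorff dimension
zero. Let $J_0$ be the free Jacobi matrix, $a_n\equiv1$, $b_n\equiv0$.

\begin{mainthm}\label{thA}
Let $X$ be an infinite compact Abelian group, and let the multiples of $\tau\in X$ be
dense in $X$. Let $\Sigma\subset(-2,2)$ be compact and $0<\varepsilon<1$. Then there are
continuous functions $\mathcal P,\mathcal Q:X\to\R$ such that the Jacobi matrices
$J_\xi$, $\xi\in X$, with
\[
a_n=\mathcal P(\xi+n\tau),\qquad b_n=\mathcal Q(\xi+n\tau),
\]
satisfy $\|J_\xi-J_0\|<\varepsilon$ and have the following properties.
\begin{itemize}
\item[(i)] Their common spectrum $E$ contains $\Sigma$, and $E\setminus\Sigma$ is
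$\varkappa$-null.
\item[(ii)] Each $J_\xi$ is reflectionless on $\Sigma$. Its a.c.\ part is unitarily
equivalent to multiplication by $x$ in $L^2(\Sigma,dx;\C^2)$.
\item[(iii)] The Lyapunov exponent is continuous and vanishes on $E$.
\end{itemize}
\end{mainthm}

\begin{mainthm}\label{thB}
Let $X$ be a compact Abelian group, and let $\tau:\R\to X$ be a continuous injective
homomorphism with dense range. Let $\Sigma\subset(0,\infty)$ be closed in $\R$ and
$\varepsilon>0$. Then there is a continuous function $\mathcal V:X\to(-\varepsilon,\varepsilon)$
such that the operators $-d^2/dt^2+\mathcal V(\xi+\tau(t))$ in $L^2(\R)$, $\xi\in X$,
have properties \emph{(i)} and \emph{(ii)}.
\end{mainthm}

A set $\Sigma$ is \emph{essentially closed} if it coincides with the support of Lebesgue
measure restricted to $\Sigma$. Every a.c.\ spectrum is of this kind. An affine change
of the spectral parameter (a shift, in the second case) gives the following.

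\begin{maincor}\label{corC}
A set is the a.c.\ spectrum of an almost periodic Jacobi matrix if and only if it is
essentially closed and bounded. It is the a.c.\ spectrum of an almost periodic
Schr\"odinger operator on the line if and only if it is essentially closed and bounded
from below. In both cases the coefficients may be taken limit periodic. They may also be
taken quasi-periodic, with any given irrational frequency in the first case and any two
given rationally independent frequencies in the second.
\end{maincor}

Stationary operators with prescribed spectral data were constructed by Kotani \cite{Ko}
and Carmona--Kotani \cite{CK}, see also \cite{HR}. These constructions do not give
almost periodicity, and a.c.\ spectrum does not imply it \cite{Av2,VY,DY}. Almost
periodic operators with a given infinite-gap spectrum were obtained by Levitan \cite{Le}
under conditions on the gaps, and by Sodin--Yuditskii \cite{SY1,SY2} for homogeneous
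sets. The latter theory extends to Widom domains with the Direct Cauchy Theorem
\cite{VY,DY}; see \cite{DLS} for recent work in the Widom setting. To our knowledge,
nothing beyond this class was known about prescribing the a.c.\ spectrum. There is in fact an
obstruction: Volberg and Yuditskii \cite{VY} found sets $\Sigma$ such that
\emph{no} reflectionless Jacobi matrix with spectrum $\Sigma$ is almost periodic.
Theorem~\ref{thA} says that the obstruction always disappears after a zero-dimensional set
is added to the spectrum. The added set cannot be made polar (Remark~\ref{remsharp}).

The proof rests on two observations. All coefficients of a finite-gap Jacobi matrix are
expressed by one function $\cK=-\sum\epsilon_jG(x_j)$ of its divisor. And for Haar
measure on the isospectral torus the signs $\epsilon_j$ are independent. Thus $\cK$
behaves like a random trigonometric polynomial, and opening many gaps of heights $h_j$
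costs roughly $(\sum h_j^2)^{1/2}$ instead of Widom's sum $\sum h_j$. The probabilistic
estimate is modelled on that of Salem and Zygmund \cite{SZ}. Changing the heights of a
comb while its frequencies stay fixed goes back to Marchenko and Ostrovskii \cite{MO}.
Exponentially short bands were used by Avila \cite{Av1} to produce limit periodic
operators with spectrum of measure zero.

\section{Functional Models for Finite-gap Operators}

\subsection{Finite-gap Jacobi matrices}

A two-sided Jacobi matrix acts by $Je_n=a_ne_{n-1}+b_ne_n+a_{n+1}e_{n+1}$, $a_n>0$. Let
$r_\pm$ be the resolvent functions of its restrictions to $n\ge0$ and $n\le-1$. The
matrix is \emph{reflectionless} on a set if $1/r_+(x+i0)=\overline{a_0^2r_-(x+i0)}$
almost everywhere on this set. For Schr\"odinger operators the condition is
$m_+=-\overline{m_-}$, with the Weyl functions $m_\pm$.

Let
\[
E=[\bb_0,\ba_0]\setminus\bigcup_{j=1}^g(\ba_j,\bb_j),\qquad g\ge0,
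\]
be a union of $g+1$ proper intervals, the \emph{bands}. For the moment the gaps are
numbered from left to right. We write $G(z,z_0)$ for the Green function of
$\Omega=\overline\C\setminus E$ and $G(z)=G(z,\infty)$. Let $c_j$ be the critical point of $G$ in
the $j$-th gap, and let $w_j(z)$ be the harmonic measure of $E_j=E\cap[\bb_0,\ba_j]$.
These functions are extended to $E$ by continuity. The numbers $\omega_j=w_j(\infty)$ are
the \emph{labels} of the gaps.

Let $\frz:\mathbb D/\Gamma\to\Omega$ be a uniformization with $\frz(0)=\infty$. Let $B$ be
the Blaschke product with $|B|=e^{-G\circ\frz}$, normalized by $(\frz B)(0)=\Cp E$, and
let $\mu$ be its character. For a character $\alpha\in\Gamma^*$, let $H^2(\alpha)\subset
L^2(\alpha)$ be the spaces of functions with $f\circ\gamma=\alpha(\gamma)f$, and let
$k^\alpha$ be the reproducing kernel of $H^2(\alpha)$ at the origin. The following two
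theorems are known, see \cite{SY2,VY} and \cite[Section 1.1]{EPY}.

\begin{theorem}\label{thmodel}
The functions $e_n^\alpha=B^nk^{\alpha\mu^{-n}}/\sqrt{k^{\alpha\mu^{-n}}(0)}$, $n\in\Z$,
form an orthonormal basis of $L^2(\alpha)$, and those with $n\ge0$ span $H^2(\alpha)$. In
this basis, multiplication by $\frz$ is a Jacobi matrix $J(\alpha)$ with spectrum $E$,
reflectionless on $E$, with Lyapunov exponent $G$. Its coefficients satisfy
\[
a_n(\alpha)=a_0(\alpha\mu^{-n}),\quad b_n(\alpha)=b_0(\alpha\mu^{-n}),\quad
a_0(\alpha)=\Cp E\,\sqrt{k^\alpha(0)/k^{\alpha\mu}(0)}.
\]
\end{theorem}

A \emph{divisor} is a collection $D=\{(x_j,\epsilon_j)\}_{j=1}^g$ with
$x_j\in[\ba_j,\bb_j]$ and $\epsilon_j=\pm1$. The two signs are identified at the
endpoints of a gap.

\begin{theorem}\label{thdiv}
There is a homeomorphism $D\mapsto\alpha$ of the set of divisors onto $\Gamma^*$ such
that, with $z=\frz(\zeta)$,
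\begin{equation}\label{edivisor}
|e_0^\alpha(\zeta)|^2=\prod_{j=1}^g\left|\frac{z-x_j}{z-c_j}\right|
e^{-G(z,c_j)-\epsilon_jG(z,x_j)}.
\end{equation}
\end{theorem}

\subsection{The Abel map and the function $\cK$}

Let $\T=\R/\Z$. We identify $\Gamma^*$ with $\T^g$: the $j$-th coordinate of the character
of $f$ is the increment of $\frac1{2\pi}\arg f$ along a positively oriented loop around
$E_j$. Then $\mu=-\omega$, where $\omega=(\omega_1,\dots,\omega_g)$. Computing the flux of
the logarithm of \eqref{edivisor} through these loops gives $\alpha=\alpha^0+\cA(D)$,
where $\alpha^0$ depends only on $E$ and
\begin{equation}\label{abel}
\cA_j(D)=\frac12\sum_{i=1}^g\epsilon_i\bigl(\delta_{i\le j}-w_j(x_i)\bigr)\pmod 1 .
\end{equation}
Here $\delta_{i\le j}$ is $0$ if the gap $i$ lies to the right of the gap $j$, and $1$
otherwise. We use $\phi=\alpha-\alpha^0$ as the coordinate on the torus, write
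$J_E(\phi)=J(\alpha)$, and define the continuous function $\cK:\T^g\to\R$ by
\begin{equation}\label{defK}
\cK(\cA(D))=-\sum_{i=1}^g\epsilon_iG(x_i).
\end{equation}
By \eqref{edivisor}, $\log k^\alpha(0)=\cK(\phi)-\sum_jG(c_j)$.

\begin{lemma}\label{lcoef}
Let $\rho(\phi)=\Cp E\cdot\exp\{\cK(\phi)-\cK(\phi-\omega/2)\}$. The coefficients of
$J_E(\phi)$ satisfy $a_n(\phi)=a_0(\phi+n\omega)$, $b_n(\phi)=b_0(\phi+n\omega)$, and
\[
a_0(\phi)^2=\rho(\phi)\rho(\phi-\omega/2),\qquad
b_0(\phi)=\ba_0-\rho(\phi)-\rho(\phi+\omega/2).
\]
\end{lemma}

\begin{proof}
Only the last formula is not contained in Theorem~\ref{thmodel}. The function
$(\frz-\ba_0)B$ is bounded and has no zeros in $\mathbb D$. Let $O$ be its square root with
$O(0)=\sqrt{\Cp E}$. The character $\nu$ of $O$ has coordinates $-\omega_j/2$. On the unit
circle, $|O|^2=\ba_0-\frz$ and $\overline O=-O/B$. Hence $\ba_0-b_0=\|Oe_0^\alpha\|^2$.

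We expand $Oe_0^\alpha\in H^2(\alpha\nu)$ in the basis $e_n^{\alpha\nu}$. By the reproducing
property, the coefficient with $n=0$ is $O(0)\sqrt{k^\alpha(0)/k^{\alpha\nu}(0)}$. For
$n\ge1$,
\[
\langle Oe_0^\alpha,e_n^{\alpha\nu}\rangle=-\langle e_0^\alpha,(O/B)e_n^{\alpha\nu}\rangle .
\]
This vanishes for $n\ge2$ and equals $-O(0)\sqrt{k^{\alpha\nu^{-1}}(0)/k^\alpha(0)}$ for
$n=1$. The squares of the two remaining coefficients are $\rho(\phi)$ and
$\rho(\phi+\omega/2)$.
\end{proof}

\begin{lemma}\label{lsigns}
Let $\phi$ be distributed according to Haar measure, and let $D=\cA^{-1}(\phi)$. Then,
conditionally on $x_1,\dots,x_g$, the signs $\epsilon_1,\dots,\epsilon_g$ are independent
and take each value with probability $1/2$.
\end{lemma}

\begin{proof}
For fixed signs, $\cA$ is smooth and injective on $\prod(\ba_i,\bb_i)$. By \eqref{abel}, the
modulus of its Jacobian is $2^{-g}|\det(w_j'(x_i))|$, which does not depend on the signs.
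The divisors in which some $x_i$ is an endpoint are mapped to a set of measure zero.
\end{proof}

\begin{lemma}\label{llip}
Let $\ell$ be the length of the shortest band and $\Lambda=\log(4(\ba_0-\bb_0)/\ell)$. For
$\phi\in\T^g$ and $\delta\in\R^g$,
\[
|\cK(\phi+\delta)-\cK(\phi)|\le2\Lambda\sum_j|\delta_j|.
\]
\end{lemma}

\begin{proof}
Let $\sigma_0,\dots,\sigma_g$ be the equilibrium measures of the individual bands. Put
\[
\sigma=\sum_{j=1}^g\delta_j(\sigma_{j-1}-\sigma_j),\qquad
F(z)=\exp\int\log(z-x)\,d\sigma(x).
\]
Then $F(\infty)=1$, and $F$ has character $\delta$ because $\sigma(E_j)=\delta_j$. On $E$,
each function $\int\log|z-x|\,d\sigma_j(x)$ lies between $\log(\ell/4)$ and
$\log(\ba_0-\bb_0)$. So $|\log|F||\le\Lambda\sum|\delta_j|$ on $E$, and hence in $\Omega$.
Multiplication by $F\circ\frz$ maps $H^2(\alpha)$ onto $H^2(\alpha+\delta)$. It remains to
use $k^\alpha(0)=\max\{|f(0)|^2/\|f\|^2: f\in H^2(\alpha)\}$.
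\end{proof}

\subsection{Combs}

We treat Jacobi matrices (the \emph{discrete case}) and Schr\"odinger operators (the
\emph{continuum case}) together. Let $\Pi_0$ be the half-strip $0<\Re w<\pi$, $\Im w>0$ in
the discrete case, and the quadrant $\Re w>0$, $\Im w>0$ in the continuum case. Take
distinct labels $\omega_j$ in $(0,1)$, respectively in $(0,\infty)$, and heights $h_j>0$. They
define the comb
\[
\Pi=\Pi_0\setminus\bigcup_{j=1}^g\{\pi\omega_j+iy:\ 0<y\le h_j\}.
\]
Let $\Theta:\C_+\to\Pi$ be the conformal map with $\Theta(\infty)=\infty$, normalized by
$\Theta(-2)=0$, $\Theta(2)=\pi$ in the discrete case, and by $\Theta(0)=0$,
$\Theta(z)\sim\sqrt z$ in the continuum case. We recall the standard facts \cite{MO,EY}.

The set $E=\{x\in\R:\Theta(x)\in\R\}$ has $g$ gaps, which correspond to the slits. Its
convex hull is $[-2,2]$, respectively $[0,\infty)$. The function $N=\frac1\pi\Re\Theta$ is
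nondecreasing on $\R$, strictly increasing on each band, and equal to $\omega_j$ on the
$j$-th gap. The function $u=\Im\Theta$, extended by $u(\bar z)=u(z)$, is subharmonic with
Riesz measure $dN$, and its maximum over the $j$-th gap is $h_j$. In the discrete case
$u=G$, and the $\omega_j$ are the labels defined above. In the continuum case
$u(z)\ge|\Im\sqrt z|$.

\subsection{Finite-gap Schr\"odinger operators}

Let $E$ be given by a comb in the continuum case. The map $z\mapsto-1/(z+1)$ sends
$E\cup\{\infty\}$ onto a finite-gap set $\tilde E$ with convex hull $[-1,0]$, and preserves
the order of the gaps. We define $\cA$ and $\cK$ for $E$ to be those of $\tilde E$. By
conformal invariance they are given by \eqref{abel} and \eqref{defK}, with $G(x_i)$
replaced by $G(x_i,-1)$. Let
\[
y(z)^2=-z\prod_{j}(z-\ba_j)(z-\bb_j),\qquad y(z)\sim z^g\sqrt{-z}\quad(z\to-\infty).
\]
The next theorem is classical, see \cite[Chapter 1]{GH} and \cite{SY1}.

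\begin{theorem}\label{thcont}
For $\phi\in\T^g$ let $\{(x_j(t),\epsilon_j(t))\}=\cA^{-1}(\phi+t\omega)$ and
\[
V_\phi(t)=\sum_j(\ba_j+\bb_j-2x_j(t)).
\]
Then $V_\phi$ is smooth, and $-d^2/dt^2+V_\phi$ has spectrum $E$ and is reflectionless on
$E$. Its Lyapunov exponent is $u$, and the diagonal of its resolvent kernel is
$\prod_j(z-x_j(t))/(2y(z))$. Moreover,
\[
x_j'=\frac{2\epsilon_jy(x_j)}{\prod_{i\ne j}(x_j-x_i)},\qquad
V_\phi^2-\tfrac12V_\phi''=\sum_j(\ba_j^2+\bb_j^2-2x_j^2).
\]
\end{theorem}

Let $R_\phi(t)$ be the diagonal of the resolvent kernel at $z=-1$. It is the normalized
product of the two Weyl solutions, so it satisfies
\begin{equation}\label{VfromR}
(R_\phi')^2-2R_\phi R_\phi''+4(V_\phi+1)R_\phi^2=1 .
\end{equation}

\begin{lemma}\label{lcont}
$\dfrac{d}{dt}\cK(\phi+t\omega)=2u(-1)-\dfrac1{R_\phi(t)}$.
\end{lemma}

\begin{proof}
In the gaps,
\[
\partial_xG(x,-1)=-\frac{y(-1)P(x)}{(x+1)y(x)},
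\]
where $P$ is a polynomial with $\deg P\le g$ and $P(-1)=1$. Let $p$ be its coefficient of
$x^g$. By Theorem~\ref{thcont} and the residue theorem,
\[
\frac d{dt}\cK(\phi+t\omega)=2y(-1)\sum_j\frac{P(x_j)}{(x_j+1)\prod_{i\ne j}(x_j-x_i)}
=2y(-1)p-\frac1{R_\phi(t)} .
\]
Since $\cK$ is bounded, $2y(-1)p$ is the mean value of $1/R_\phi$. Now $1/R_\phi$ is the
logarithmic derivative of the ratio of the Weyl solutions, so this mean is $2u(-1)$.
\end{proof}

\section{Opening Many Gaps at Once}

\subsection{Main Lemma}

Let $E$ be a compact finite-gap set with $g$ gaps. Let $E^{(q)}$ be finite-gap sets with
the same convex hull, where $q\to\infty$ along a sequence. Assume that $E^{(q)}$ has $g$
\emph{old} gaps and $n=n(q)$ \emph{new} gaps, and that for some constant $C$:
\begin{itemize}
\item[(a)] the endpoints of the old gaps converge to those of the gaps of $E$, and the
bands adjacent to the old gaps have length at least $1/C$;
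\item[(b)] $n\le Cq$, and $G^{(q)}\le Cq^{-3/4}$ on the new gaps;
\item[(c)] every band of $E^{(q)}$ has length at least $e^{-Cq}$.
\end{itemize}
The superscript $(q)$ marks objects related to $E^{(q)}$. We write the points of its torus
as $(\phi,\psi)\in\T^g\times\T^n$, separating old and new gaps. Below, $C$ and $c$ are
positive constants independent of $q$.

\begin{lemma}\label{lmain}
Assume \emph{(a)--(c)}. For each $q$ let $\eta\in\T^n$ and $\bk\in\Z^n$ be given, with
$|k_i|\le Cq$. Then $G^{(q)}-G\to0$ uniformly on $\C$, and there are $\psi^{(q)}\in\T^n$
such that
\[
\cK^{(q)}(\phi,\ \psi^{(q)}+\theta\bk+l\eta)-\cK(\phi)\to0
\]
uniformly in $\phi\in\T^g$, $\theta\in\T$ and $l\in\{0,1\}$.
\end{lemma}

\begin{proof}
\emph{Step 1: Green functions.} By (a), $E^{(q)}$ lies in a shrinking neighbourhood of
$E$, so $G\to0$ uniformly on $E^{(q)}$. A point of $E\setminus E^{(q)}$ lies either in a new
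gap, or in an old gap at distance $o(1)$ from an adjacent band. In the first case (b)
applies. In the second case $G^{(q)}$ is dominated by the Green function of this band, whose
length is at least $1/C$. So $G^{(q)}-G\to0$ uniformly on $E\cup E^{(q)}$. The difference is
bounded and harmonic off this set, so it tends to zero uniformly on $\overline\C$.

\emph{Step 2: harmonic measures.} Fix an old gap $j$. Consider the circle, centered on
$\R$, through $\bb_0-1$ and the midpoint of $(\ba_j,\bb_j)$. For large $q$ we have
$G,G^{(q)}\ge c$ on this circle. Let $\chi$ be the indicator function of the disk it bounds.
The maximum principle, applied inside and outside the circle, gives
\begin{equation}\label{wbound}
|w_j^{(q)}-\chi|\le G^{(q)}/c,\qquad |w_j-\chi|\le G/c .
\end{equation}
Hence $w_j^{(q)}-w_j\to0$ uniformly on $E\cup E^{(q)}$, and therefore on $\overline\C$. Also,
by (b) and \eqref{wbound},
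\begin{equation}\label{newsmall}
|\delta_{i\le j}-w_j^{(q)}(x)|\le Cq^{-3/4}\quad\text{for $x$ in a new gap $i$.}
\end{equation}

\emph{Step 3: one random point.} Let $(\phi,\psi)$ be Haar distributed, with divisor
$\{(x_i,\epsilon_i)\}$. Consider the contributions of the new gaps to \eqref{defK} and to
the old coordinates in \eqref{abel}:
\[
S_0=\sum_{i\ \mathrm{new}}\epsilon_iG^{(q)}(x_i),\qquad
S_j=\frac12\sum_{i\ \mathrm{new}}\epsilon_i\bigl(\delta_{i\le j}-w_j^{(q)}(x_i)\bigr),
\quad j\ \text{old}.
\]
By (b) and \eqref{newsmall}, in each of these $g+1$ sums the squares of the terms add up to
at most $Cq\cdot q^{-3/2}=Cq^{-1/2}$. Call $(\phi,\psi)$ \emph{good} if all the sums are at
most $q^{-1/8}$ in modulus. We condition on the $x_i$, and apply Lemma~\ref{lsigns} and
Hoeffding's inequality
\[
\mathbb P\Bigl(\Bigl|\sum\epsilon_it_i\Bigr|>t\Bigr)\le2\exp\Bigl(-t^2\big/\Bigl(2\sum t_i^2\Bigr)\Bigr).
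\]
It follows that the points which are not good have measure at most $C\exp(-cq^{1/4})$.

Let $(\phi,\psi)$ be good. Move the old points of its divisor into the gaps of $E$ by
increasing affine maps, keeping the signs. This gives a divisor $D$ for $E$. By (a) and
Steps 1 and 2,
\[
\cA(D)=\phi+o(1),\qquad \cK^{(q)}(\phi,\psi)=\cK(\cA(D))+o(1).
\]
Since $\cK$ is uniformly continuous, we conclude that
\begin{equation}\label{good}
\cK^{(q)}(\phi,\psi)-\cK(\phi)\to0\quad\text{uniformly over all good points.}
\end{equation}

\emph{Step 4: a net.} Choose a $q^{-2}$-net $\{\phi_r\}$ in $\T^g$ and a $q^{-4}$-net
$\{\theta_s\}$ in $\T$, with $O(q^{2g})$ and $O(q^4)$ points. If $(\phi^*,\psi^*)$ is Haar
distributed, then so is each of the $O(q^{2g+4})$ points
\begin{equation}\label{net}
(\phi^*+\phi_r,\ \psi^*+\theta_s\bk+l\eta).
\end{equation}
By Step 3, for large $q$ we can fix $(\phi^*,\psi^*)$ so that all of them are good. Put
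$\psi^{(q)}=\psi^*$. Since $\sum|k_i|\le Cq^2$, every point
$(\phi,\psi^*+\theta\bk+l\eta)$ is within $\ell^1$-distance $Cq^{-2}$ of a point
\eqref{net}. By (c) and Lemma~\ref{llip}, $\cK^{(q)}$ is Lipschitz with constant $Cq$. So the
claim follows from \eqref{good}.
\end{proof}

\subsection{Finite-gap families over $X$}

We regard the characters of $X$ as homomorphisms $\chi:X\to\T$. In the discrete case let
$\fM\subset\T$ be the group of all values $\chi(\tau)$. In the continuum case let
$\fM\subset\R$ be the group of all $\omega$ for which $\chi(\tau(t))=\omega t$ for some $\chi$.
In both cases a character is determined by the corresponding element of $\fM$. Under the
assumptions of Theorem~\ref{thA}, $\fM$ is infinite. Under those of Theorem~\ref{thB}, it
is not cyclic, hence dense in $\R$.

\begin{definition}
Let $E$ be given by a comb with labels $\omega_j\in\fM$, and let $\chi_E:X\to\T^g$ consist of
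the corresponding characters. Fix $\phi^0\in\T^g$ and put $\phi(\xi)=\phi^0+\chi_E(\xi)$.
The operators
\[
H_\xi=J_E(\phi(\xi)),\quad\text{respectively}\quad H_\xi=-d^2/dt^2+V_{\phi(\xi)},
\]
are called a \emph{finite-gap family} with spectrum $E$.
\end{definition}

By Lemma~\ref{lcoef} and Theorem~\ref{thcont}, the coefficients of such a family are
continuous functions on $X$ sampled along the orbit of $\xi$, as in Theorems \ref{thA} and
\ref{thB}. For $g=0$ we get the free operator.

We will take new labels from fine grids in $\fM$. There are arbitrarily large $q$, and
elements $\vartheta=\vartheta(q)\in\fM$, with the following property:
\begin{equation}\label{grid}
\text{neighbouring points of the grid }\{k\vartheta\}\text{ have distance in }
\Bigl[\frac1{2q},\frac2q\Bigr].
\end{equation}
In the continuum case take a small $\vartheta>0$, $q=1/\vartheta$, and all $k\ge1$. In the
discrete case we use $1\le k\le q$ and reduce modulo $1$. If $\fM$ contains an irrational
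$\vartheta$, let $q$ be a denominator of one of its continued fraction convergents.
Otherwise $\fM$ has elements $\vartheta$ of arbitrarily large finite order $q$.

\begin{proposition}\label{pstep}
Let $H_\xi$ be a finite-gap family with spectrum $E$. Let $\Sigma\subset\intr E$ be closed,
let $K\subset\R\setminus\Sigma$ be compact, and let $\delta>0$. Then there is a finite-gap
family $H'_\xi$ with spectrum $E'$ such that
\begin{itemize}
\item[(i)] $\Sigma\subset\intr E'$;
\item[(ii)] $E'\cap K$ is covered by finitely many open intervals $I$ with
$\sum\varkappa(|I|)<\delta$;
\item[(iii)] $\sup_\xi\|H'_\xi-H_\xi\|<\delta$, and in the discrete case
$|G_{E'}-G_E|<\delta$ on $\C$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the new comb.} Let $\mathcal L$ consist of the labels of $E$, the point $0$,
and in the discrete case the point $1$. Since $\Sigma\subset\intr E$, the closed set
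$N(\Sigma)$ is disjoint from the compact set $N(K)\cup\mathcal L$. Fix $d>0$ so that the
distance between them exceeds $3d$. As $\beta\downarrow0$, the compact sets
\[
Y_\beta=\{x\in\R:\ \dist(\Theta(x),\pi\mathcal L)\le3\pi\beta\}
\]
decrease to the finite set of band edges. Fix $\beta$ so that $Y_\beta$ is covered by
finitely many open intervals with $\sum\varkappa(|I|)<\delta/2$.

The \emph{new labels} are those points $k_i\vartheta$ of the grid \eqref{grid} which lie
within $2d$ of $N(K)$ and at distance at least $\beta$ from $\mathcal L$. Their number is
$n\le Cq$, and $|k_i|\le Cq$. At each new label we add to the comb of $E$ a slit of height
\[
h=q^{-3/4},
\]
leaving the old slits as they are. Let $\Pi^{(q)}$ be the resulting comb and $E^{(q)}$ its
set. We show that $E'=E^{(q)}$ works for large $q$.

\emph{Step 2: convergence of the maps.} The domains $\Pi^{(q)}$ converge to $\Pi$ in the
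sense of kernel convergence. Since $h\to0$, their complements are uniformly locally
connected in the spherical metric. By \cite[Theorem 1.8 and Corollary 2.4]{Po}, the Riemann
maps normalized at an interior point converge uniformly on the closed disk. The same then
holds for the maps normalized at three simple boundary points. In the discrete case this means that
\begin{equation}\label{conv}
\Theta^{(q)}\to\Theta\quad\text{uniformly on $\overline{\C_+}$ in the spherical metric.}
\end{equation}
In the continuum case, normalize first at $0$, $-1$ and $\infty$. By reflection, the functions
$(\Theta^{(q)})^2/z$ are then holomorphic in a fixed neighbourhood of infinity, so their
values at infinity tend to $1$. Hence \eqref{conv} holds for our normalization too. In
particular, all gaps of all $E^{(q)}$ lie in a fixed bounded interval.

The labels of $E^{(q)}$ and the points of $\mathcal L$ stay at distance at least $d$ from
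$N(\Sigma)$. So \eqref{conv} gives (i) for large $q$.

\emph{Step 3: the bands that meet $K$.} Let $I$ be a band of $E^{(q)}$ between two new
labels $\omega'$ and $\omega'+\Delta$, with $\Delta\le2/q$. The rectangle
$(\pi\omega',\pi\omega'+\pi\Delta)\times(0,h)$ lies in $\Pi^{(q)}$. The function
$\zeta=\cos((w-\pi\omega')/\Delta)$ maps it onto the lower half of the ellipse with foci $\pm1$
and minor semi-axis $\sinh(h/\Delta)$. Consider $z=(\Theta^{(q)})^{-1}(w)$ as a function of
$\zeta$. It is real on the real axis, so it extends holomorphically to the whole ellipse. By
\eqref{conv} it is bounded there by a constant $C$. It maps $[-1,1]$ onto $I$. The Schwarz
lemma now gives
\[
|I|\le\frac{C}{\sinh(h/\Delta)}\le C\exp(-q^{1/4}/2).
\]
There are at most $Cq$ such bands. They are covered by open intervals with
$\sum\varkappa(|I|)\le Cq\cdot q^{-5/4}$, which tends to zero.

Now let $x\in K\cap E^{(q)}$, with $q$ large. If $\dist(N^{(q)}(x),\mathcal L)\le2\beta$, then
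$x\in Y_\beta$ by \eqref{conv}. Otherwise the grid points next to $N^{(q)}(x)$ on both sides
are new labels, so $x$ lies in one of the bands just considered. This proves (ii).

\emph{Step 4: the hypotheses of the Main Lemma.} Let $j$ be an old label. The closed gap of
$E^{(q)}$ with this label is $\{N^{(q)}=\omega_j\}$. By \eqref{conv}, its limit points lie
in $\{N=\omega_j\}=[\ba_j,\bb_j]$. Conversely, on a compact subinterval of $(\ba_j,\bb_j)$ we
have $u^{(q)}>h$ for large $q$. So this subinterval lies in an old gap, which must be the one
with label $\omega_j$. Thus the endpoints converge. On the adjacent bands $N^{(q)}$
increases by at least a fixed amount, so by \eqref{conv} their lengths are bounded below.
This is (a).

In the discrete case (b) holds because $G^{(q)}=u^{(q)}$. In the continuum case, on the
circle $|z+1|=1/2$ we have $G^{(q)}(z,-1)\le C$ and $u^{(q)}(z)\ge c$, by comparison with the
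set $[0,\infty)$. By the maximum principle, $G^{(q)}(\cdot,-1)\le Cu^{(q)}$ outside this circle.
This gives (b) for $\tilde E^{(q)}$.

Every bounded band $I$ has $dN^{(q)}$-measure at least $1/(2q)$. If $|I|<1$ and $x\in I$, then
$u^{(q)}(x)=0$, and Jensen's formula gives
\[
\frac1{2q}\log\frac1{|I|}\le\frac1{2\pi}\int_0^{2\pi}u^{(q)}(x+e^{is})\,ds\le C .
\]
This is (c). In the continuum case (a) and (c) pass to $\tilde E^{(q)}$, because the gaps
stay in a fixed bounded interval.

Let $\omega^{\mathrm{new}}$ be the real vector of new labels, so that
$\omega^{\mathrm{new}}=\vartheta\bk$ (modulo $1$ in the discrete case). We apply
Lemma~\ref{lmain} with this $\bk$ and $\eta=\omega^{\mathrm{new}}/2$. Let $\chi$ be the character
corresponding to $\vartheta$. We define $H'_\xi$ to be the finite-gap family with spectrum
$E^{(q)}$ and phase
\[
\Phi(\xi)=\bigl(\phi(\xi),\ \psi^{(q)}+\chi(\xi)\bk\bigr).
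\]

\emph{Step 5: proof of \emph{(iii)} in the discrete case.} Put
$\omega^{(q)}=(\omega,\omega^{\mathrm{new}})$. For every $m\in\Z$, the new part of
$\Phi(\xi)+m\omega^{(q)}/2$ has the form $\psi^{(q)}+\theta\bk+l\eta$ with $l\in\{0,1\}$.
Therefore
\[
\cK^{(q)}(\Phi(\xi)+m\omega^{(q)}/2)-\cK(\phi(\xi)+m\omega/2)\to0
\]
uniformly in $\xi$ and $m$. Also $G^{(q)}-G\to0$ uniformly, and so $\Cp E^{(q)}\to\Cp E$. By
Lemma~\ref{lcoef}, the coefficients of $H'_\xi-H_\xi$ tend to zero uniformly.

\emph{Step 6: proof of \emph{(iii)} in the continuum case.} Write $V^{(q)},R^{(q)}$ and
$V,R$ for the functions that belong to $\Phi(\xi)$ and $\phi(\xi)$. All bounds below are
uniform in $q$, $\xi$ and $t$.

The gaps lie in a fixed interval. So the two trace formulas of Theorem~\ref{thcont} bound
$V^{(q)}$ and its second derivative, and hence its first derivative. The product formula
gives $c\le R^{(q)}\le C$. Differentiating \eqref{VfromR}, we get
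\[
R'''=4(V+1)R'+2V'R,
\]
and the same equation for $R^{(q)}$. Together with the Landau--Kolmogorov inequality
$\|f'\|_\infty\le C\|f\|_\infty^{2/3}\|f'''\|_\infty^{1/3}$, this bounds the first three derivatives of
$R^{(q)}$.

By Lemma~\ref{lmain}, the function
\[
F_q(t)=\cK^{(q)}(\Phi(\xi)+t\omega^{(q)})-\cK(\phi(\xi)+t\omega)
\]
tends to zero uniformly. By Lemma~\ref{lcont},
\[
F_q'=2\bigl(u^{(q)}(-1)-u(-1)\bigr)-\frac1{R^{(q)}}+\frac1R .
\]
So the fourth derivative of $F_q$ is bounded. By interpolation, its first three derivatives tend
to zero uniformly. Since $u^{(q)}(-1)\to u(-1)$, the difference $R^{(q)}-R$ tends to zero
uniformly together with two derivatives. Now \eqref{VfromR} gives $V^{(q)}-V\to0$ uniformly.
\end{proof}

\section{Operators with Prescribed Absolutely Continuous Spectrum}

\subsection{Proof of Theorems \ref{thA} and \ref{thB}}

Let $H^0_\xi$ be the free operator. Its spectrum contains $\Sigma$ in its interior. Put
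\[
K_m=\{x\in[-m,m]:\ \dist(x,\Sigma)\ge1/m\},\qquad m\ge1.
\]
We apply Proposition~\ref{pstep} successively, with $K=K_m$ and $\delta=\delta_m\le2^{-m-1}\varepsilon$.
This gives finite-gap families $H^m_\xi$ with spectra $E^m\supset\Sigma$. It also gives open sets
$U_m\supset E^m\cap K_m$, each a finite union of intervals with $\sum\varkappa(|I|)<\delta_m$.
The compact set $K_m\setminus U_m$ has positive distance $d_m$ from $E^m$. We choose the later
constants so small that
\begin{equation}\label{tail}
\sum_{l>m}\delta_l<d_m\quad\text{for every }m .
\end{equation}

The sampling functions of $H^m_\xi$ converge uniformly on $X$. Their limits are continuous,
and they define operators $H_\xi$ with $\|H_\xi-H^0_\xi\|<\varepsilon$. The spectrum $E$ of
$H_\xi$ is the limit of the $E^m$ in the Hausdorff distance. So it does not depend on $\xi$, and it
contains $\Sigma$. By \eqref{tail}, $E\cap K_m\subset U_m$. For fixed $l$, the set $E\cap K_l$ is
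therefore contained in $U_m$ for all $m\ge l$, and is $\varkappa$-null. Since
$\bigcup K_l=\R\setminus\Sigma$, this proves (i).

Each $H^m_\xi$ is reflectionless on $\Sigma$. Among operators with uniformly bounded
coefficients, those which are reflectionless on a fixed set form a closed class, even for
local convergence of the coefficients \cite{Re1,Re2}. So $H_\xi$ is reflectionless on
$\Sigma$. Consequently both half-line Weyl functions have positive imaginary part almost
everywhere on $\Sigma$, and $H_\xi$ has a.c.\ spectrum of multiplicity two there. The rest of
$E$ has Lebesgue measure zero. This proves (ii).

Finally, consider the discrete case. The Lyapunov exponents $G_{E^m}$ converge uniformly on $\C$ to a
continuous subharmonic function $G_\infty$. It vanishes on $E$, because $G_{E^m}=0$ on $E^m$.
The densities of states converge weakly, and the off-diagonal sampling functions converge
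uniformly to a positive function. By the Thouless formula, the Lyapunov exponent of $H_\xi$
equals $G_\infty$ off the real axis. Both functions are subharmonic, so they agree everywhere.
This proves (iii). \qed

\subsection{Concluding remarks}

\begin{remark}\label{remsharp}
The set $E\setminus\Sigma$ in Theorem~\ref{thA} cannot in general be made polar. In particular, the
exponent $5$ in $\varkappa$ cannot be replaced by $1$. Indeed, let $\Sigma$ be one of the sets of
\cite{VY} which carry no almost periodic reflectionless matrix. By the Thouless formula the
density of states has finite logarithmic energy, so it does not charge polar sets. Its support
is $E$. If $E\setminus\Sigma$ were polar, we would have $E=\Sigma$, which contradicts (ii).
\end{remark}

\begin{remark}
The set $\Sigma$ may have measure zero. Hence, for every irrational frequency and every
$s\in[0,1]$, there is a quasi-periodic Jacobi matrix whose spectrum has Hausdorff dimension $s$
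and whose Lyapunov exponent vanishes on the spectrum. The induction can also be started from any
finite-gap family whose spectrum contains $\Sigma$ in its interior.
\end{remark}

\begin{remark}
Our results describe the a.c.\ spectrum as a closed set, and they realize every closed set as
an essential support of the a.c.\ part. We do not describe the essential supports that are not
closed. These are not arbitrary, since the zero set of a Lyapunov exponent is finely closed. We
also do not claim that the operators are purely absolutely continuous, and we do not treat
discrete Schr\"odinger operators, for which $a_n\equiv1$ is imposed.
\end{remark}

\end{document}
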